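\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\D}{\mathcal D}
\newcommand{\Res}{\mathcal R}
\newcommand{\son}{\theta_{\mathrm{son}}}
\newcommand{\tn}[1]{[\![#1]\!]}

\begin{document}

\title[Stability of Mixed-Type and Transonic Conical Flows]
{Stability of Mixed-Type and Transonic Conical Potential Flows Past
Three-Dimensional Perturbed Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

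\begin{abstract}
When a supersonic stream meets a circular cone, there is a range of cone angles for
which the self-similar flow is supersonic just behind the attached shock and is then
compressed smoothly to subsonic speed. We prove that every such mixed-type flow is
structurally stable for the three-dimensional steady potential flow equation, at every
incoming Mach number and for every adiabatic exponent $\gamma\ge1$. Both the cone and the
incoming flow may be perturbed, and the perturbations need not be symmetric or decay.
The perturbed flow has a single shock and a regular sonic surface. The same stability
holds for the transonic conical shocks on the whole weak branch, and on the strong
branch outside a discrete set of angles. At each excluded angle the stability estimate
is false. The proof rests on an exact form of the linearized shock condition, which
rules out all non-real eigenvalues in the relevant half-plane, whatever the type of the
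equation. The real eigenvalues are treated by an explicit barrier, and a multiplier
gives an energy estimate across the sonic cone. We also determine the limits of the
solution at the vertex and at infinity when the data are asymptotically conical.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies the structural stability of steady three-dimensional (3-D) potential
flows past a pointed body, when the incoming flow is supersonic and the flow on the body
is subsonic. For a circular cone, the self-similar flows with an attached shock were
found by Busemann \cite{Bu} and Taylor--Maccoll \cite{TM}; see also \cite{CF}. The gas
keeps slowing down after it has crossed the shock. The flow between the shock and the
cone may therefore be supersonic, subsonic, or of \emph{mixed type}: supersonic near the
shock and subsonic near the body. The third regime has no counterpart for a straight
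wedge. It is a classical example of deceleration through the speed of sound without a
shock, and such a compression was observed by Solomon \cite{So}. On the other hand,
Morawetz \cite{Mo} showed that shock-free transonic flows past profiles can be destroyed
by arbitrarily small changes of the profile. The question is whether the mixed-type
conical flows survive a change of the body. We show that they all do.

The velocity potential $\Phi$ and the density $\rho$ satisfy
\begin{equation}\label{eq}
\operatorname{div}(\rho\nabla\Phi)=0,
\end{equation}
together with the Bernoulli law
\begin{equation}\label{bern}
\frac12|\nabla\Phi|^2+\frac1{M_\infty^2}\int_1^\rho s^{\gamma-2}\dd s=\frac12 .
\end{equation}
Here $\gamma\ge1$, the sound speed is given by $c^2=M_\infty^{-2}\rho^{\gamma-1}$, and
$M=|\nabla\Phi|/c$ is the Mach number. The unperturbed incoming flow has potential
$x_1$, density $1$, and Mach number $M_\infty>1$. Let $(R,\theta,\omega)$ be spherical
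coordinates about the positive $x_1$-axis, with $\omega\in\T=\R/2\pi\mathbb Z$, and put
$\tau=\log R$ and $\theta_M=\arcsin(1/M_\infty)$.

Each shock angle $\theta_s\in(\theta_M,\pi/2)$ determines a cone angle
$\theta_b=\theta_b(\theta_s)$ and a self-similar flow $\Phi_0=R\,U(\theta)$ in
$\theta_b\le\theta\le\theta_s$; see \S\ref{s2}. We continue $U$ analytically a little
beyond this interval. Two shock angles play a special role. The \emph{sonic angle}
$\son$ is the one for which the flow immediately behind the shock is sonic. The
\emph{detachment angle} $\theta_d$ is the smallest critical point of the function
$\theta_b(\cdot)$. We call $\{\theta_s<\theta_d\}$ the weak branch and
$\{\theta_s>\theta_d\}$ the strong branch. We fix an integer $N\ge4$ and make two
assumptions.

\medskip\noindent
(\textbf{A1}) The background flow $\Phi_0$ is subsonic on the cone $\theta=\theta_b$.

\smallskip\noindent
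(\textbf{A2}) The surface of the body is $\Gamma=\{\theta=\theta_b+b(\tau,\omega)\}$.
The incoming flow is a given solution $\Phi^-=x_1+R\,a(\tau,\theta,\omega)$ of
\eqref{eq}--\eqref{bern} in $\{\theta>\theta_b\}$, with density $\rho^-$, and
\[
\varepsilon:=\|a\|_{C^{N+2}(\R\times[\theta_b,\pi/2]\times\T)}
+\|b\|_{C^{N+2}(\R\times\T)}<\infty .
\]

\smallskip\noindent
All $C^j$ norms are supremum norms of derivatives in the indicated variables. Under
(A1), the flow is of mixed type exactly when $\theta_s<\son$, and such flows exist for
every $M_\infty>1$. When $\theta_s>\son$, the shock is transonic and (A1) holds
automatically.

\begin{definition}[Shock solutions]\label{def}
A \emph{shock solution} is a pair $(\Phi,\chi)$, with $\chi\in C^2(\R\times\T)$ and
$\Phi\in C^2(\overline\Omega\setminus\{0\})$, where
\[
\Omega=\{\theta_b+b(\tau,\omega)<\theta<\theta_s+\chi(\tau,\omega)\},
\]
which has the following properties.
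\begin{enumerate}
\item[(i)] Equations \eqref{eq}--\eqref{bern} hold in $\Omega$, and
$\nabla\Phi\cdot\mathbf n=0$ on $\Gamma$.
\item[(ii)] On the shock $\{\theta=\theta_s+\chi\}$,
\begin{equation}\label{RH}
\Phi=\Phi^-,\qquad(\rho\nabla\Phi-\rho^-\nabla\Phi^-)\cdot\mathbf n=0,\qquad\rho>\rho^-.
\end{equation}
\end{enumerate}
Here $\mathbf n$ is the normal to the surface in question. The distance to the
background flow is measured, in the variables $(\tau,\theta,\omega)$, by
\[
\operatorname{dist}_j(\Phi,\chi)=\|\chi\|_{C^j}+\|R^{-1}\Phi-U\|_{C^j(\Omega)} .
\]
\end{definition}

\begin{remark}
The norms in (A2) are invariant under dilations, and no decay is required as $R\to0$ or
$R\to\infty$. Thus (A2) covers cones at a small angle of attack, non-circular cones, and
curved bodies whose shapes at the vertex and at infinity are different.
\end{remark}

\begin{main}[Existence and stability]
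Let $\gamma\ge1$ and $M_\infty>1$. Then $\son<\theta_d$, and there is a set
$\Res\subset[\theta_d,\pi/2)$, with no accumulation point other than possibly $\pi/2$,
for which the following holds. Suppose that $\theta_s\notin\Res$ and that
{\rm(A1)--(A2)} hold. Then there are positive constants $\varepsilon_0,\delta_0,C$,
depending only on $(\gamma,M_\infty,\theta_s,N)$, such that {\rm(i)--(iii)} are true for
$\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item[(i)] \emph{Global existence and uniqueness.} There is a shock solution with
\begin{equation}\label{stab}
\operatorname{dist}_{N-2}(\Phi,\chi)\le C\varepsilon .
\end{equation}
It is the only shock solution with $\operatorname{dist}_2(\Phi,\chi)\le\delta_0$.

\item[(ii)] \emph{Sonic surface.} If $\Phi_0$ is of mixed type, with sonic cone
$\theta=\theta_*$, then the sonic set of $\Phi$ is a surface
$\theta=\theta_*+\chi_*(\tau,\omega)$ with $\|\chi_*\|_{C^{N-3}}\le C\varepsilon$. The gas
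crosses it transversally, from the supersonic side to the subsonic side.

\item[(iii)] \emph{Asymptotic behavior.} If $(a,b)$ is independent of $\tau$, then so
are $R^{-1}\Phi$ and $\chi$. More generally, let $(a_\pm,b_\pm)$ be such conical data, of
size at most $\varepsilon_0$, with solution $(\Phi_\pm,\chi_\pm)$ in $\Omega_\pm$.
Suppose that the derivatives of order at most two of $a-a_\pm$ and $b-b_\pm$ tend to zero
uniformly as $\tau\to\pm\infty$. Then, in the same limit, $\chi-\chi_\pm$ tends to zero
with its first derivatives, and $\nabla\Phi-\nabla\Phi_\pm\to0$ uniformly in
$\Omega\cap\Omega_\pm$.
\end{enumerate}
The set $\Res$ cannot be made smaller:
\begin{enumerate}
\item[(iv)] \emph{Resonant angles.} If $\theta_s\in\Res$, then there is $l\in\{0,1\}$
such that the data $a=0$, $b=\epsilon\cos l\omega$ do not admit shock solutions with
$\operatorname{dist}_2=O(\epsilon)$ along any sequence $\epsilon\to0+$. For $l=0$ this
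happens at every critical point of $\theta_b(\cdot)$. If $M_\infty$ is large, it also
happens for $l=1$ at some $\theta_s>\theta_d$.
\end{enumerate}
\end{main}

In particular, the theorem applies with no exception to all mixed-type flows, to the
flow with $\theta_s=\son$, and to all transonic shocks on the weak branch. It is a
statement about steady potential flow. It does not address stability in time, or flows
that are sonic or supersonic on the cone.

Most earlier work concerns the supersonic regime. Chen \cite{Ch} constructed local
solutions near the tip of a pointed body. Lien--Liu \cite{LL}, Wang--Zhang \cite{WZ}, and
Chen--Kuang--Zhang \cite{CKZ} obtained global axisymmetric solutions of bounded
variation. Global piecewise smooth solutions were found by Chen--Xin--Yin \cite{CXY} and,
for non-symmetric incoming flows, by Li--Witt--Yin \cite{LWY}. In the subsonic regime,
Chen--Fang \cite{ChF} proved stability under axisymmetric perturbations of the cone and
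of the incoming flow, for $\gamma\le2$ and large $M_\infty$. Their shock is nearly normal
and the flow behind it is nearly incompressible. Xu--Yin \cite{XY1,XY2} treated symmetric
and multidimensional perturbations of the incoming flow, also at large speed. Our theorem
needs neither a large Mach number nor symmetry, though it asks for more derivatives of
the data than \cite{ChF}.

For the mixed regime, the closest work is that of Weng--Yuan \cite{WYu}. They linearized
the axisymmetric potential equation about a smooth self-similar transonic flow, found a
multiplier and a class of admissible oblique boundary conditions, and obtained
generalized $L^2$ solutions of the linear problem. They also constructed nonlinear smooth
transonic flows that depend only on $(\theta,\omega)$, with data prescribed on fixed
boundaries. Related equations of Tricomi type govern the spiral flows studied by
Weng--Xin--Yuan \cite{WXY} and, in three dimensions, by Weng--Yang \cite{WYa}. To our
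knowledge, the nonlinear stability of the mixed-type flows with the physical boundary
conditions, namely a solid body and a free shock, has been open even for axisymmetric
perturbations.

There are three difficulties. First, the equation changes type, so that it can neither be
solved by marching downstream nor be handled by elliptic theory. Boundary value problems
for such equations are sensitive to the boundary conditions, and here we are not free to
choose them. Second, the background flow is not explicit, and there is no small parameter
in which to expand it. Third, the linear estimate gains only one derivative, while the
equation is quasilinear and the shock is a free boundary.

Our starting point is that, after a shift of $\log R$ which removes the mixed derivative,
the linearized shock condition is exactly
\[
\varphi_\theta+\kappa(\varphi_t+\varphi)=0,\qquad\kappa>0 .
\]
For a mode of homogeneity $\lambda$, the coefficient that changes sign can then be
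eliminated from the energy identity. This excludes all non-real eigenvalues with
$\operatorname{Re}\lambda>-\frac12$. For perturbations with bounded velocity, only
$\lambda=1$ with azimuthal number $0$ or $\pm1$ is left. We exclude it in the mixed
regime by an explicit solution of a Riccati inequality. The same cancellation provides
the first term of a multiplier that is coercive across the sonic cone and controls the
full gradient on both boundaries. This boundary control lets us close the nonlinear
iteration without loss of derivatives.

Several tools are taken from earlier work. The reduction to an eigenvalue problem on the
sphere is the method of Kondrat'ev \cite{Ko}. It was used for conical shocks in
\cite{ChF}, together with the classical Riccati criterion for positivity. Multipliers for
mixed equations go back to Friedrichs \cite{Fr} and Morawetz \cite{Mo}; see Gu \cite{Gu}
for several variables, and \cite{WXY,WYu} for the reduction to Tricomi form about smooth
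transonic flows. We fix the shock by a variant of the partial hodograph transformation of
Majda--Thomann \cite{MT}, and we work in the uniformly local spaces of Kato \cite{Ka}.

The plan of the paper is as follows. In \S\ref{s2} we describe the self-similar flows and
linearize about them. The eigenvalue problem and the set $\Res$ are analyzed in
\S\ref{s3}. In \S\ref{s4} we prove the energy estimate, and in \S\ref{s5} we solve the
linear problem. Parts (i) and (ii) of the theorem are proved in \S\ref{s6}, and parts
(iii) and (iv) in \S\ref{s7}.

\section{Self-Similar Solutions and the Linearized Problem}\label{s2}

For $\Phi_0=R\,U(\theta)$ the velocity is $\mathbf u=U\mathbf e_R-w\,\mathbf e_\theta$,
where $w=-U'$. We write $q^2=U^2+w^2$ and
\[
m=\frac{w^2}{c^2},\qquad n=1-m,\qquad K=1-M^2=n-\frac{U^2}{c^2},\qquad
T=U-w\cot\theta,\qquad S=\frac Tn .
\]
Equation \eqref{eq} reads $(\rho w\sin\theta)'=2\rho U\sin\theta$. In view of
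\eqref{bern}, this is
\begin{equation}\label{ode}
U'=-w,\qquad w'=U+S .
\end{equation}
It follows that
\begin{equation}\label{der}
T'=-(T+S)\cot\theta,\qquad(q^2)'=2wS,\qquad(c^2)'=-(\gamma-1)wS .
\end{equation}
The conditions \eqref{RH} at $\theta=\theta_s$ are
\begin{equation}\label{RH0}
U=\cos\theta_s,\qquad\rho w=\sin\theta_s,\qquad\rho>1 .
\end{equation}
In particular, $T=(1-1/\rho)U$ at the shock.

\begin{lemma}\label{shock}
For each $\theta_s\in(\theta_M,\pi/2]$ there is a unique state satisfying \eqref{bern}
and \eqref{RH0}. It depends analytically on $\theta_s$ and satisfies
\begin{equation}\label{shockineq}
(\gamma+1)(\rho-1)\,m\le2n .
\end{equation}
Its Mach number is strictly decreasing in $\theta_s$, and equals $1$ at exactly one angle
$\son\in(\theta_M,\pi/2)$.
\end{lemma}

\begin{proof}
By \eqref{RH0}, the Bernoulli law becomes
\begin{equation}\label{rho}
M_\infty^2\sin^2\theta_s=\int_1^\rho s^{\gamma-2}\dd s\Big/\int_1^\rho s^{-3}\dd s .
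\end{equation}
The right side is a weighted mean of $s^{\gamma+1}$ over $(1,\rho)$. It has positive
derivative in $\rho$ and increases from $1$ to $\infty$. So $\rho$ is an analytic,
increasing function of $\theta_s$, and the Mach number decreases strictly from
$M_\infty$.

The Bernoulli law can also be written as
$m=\frac2{\rho^2-1}\int_1^\rho s^{-\gamma}\dd s$. With $\delta=\rho-1$, inequality
\eqref{shockineq} is therefore equivalent to
\[
\int_1^{1+\delta}s^{-\gamma}\dd s\le\frac{\delta(2+\delta)}{2+(\gamma+1)\delta}.
\]
Both sides vanish at $\delta=0$. By Bernoulli's inequality, the derivative of the right
side satisfies
\[
\frac{4+4\delta+(\gamma+1)\delta^2}{(2+(\gamma+1)\delta)^2}
\ge\frac{1+\delta}{(1+\frac{\gamma+1}2\delta)^2}\ge(1+\delta)^{-\gamma}.
\]
This proves \eqref{shockineq}, and hence $n>0$. For $\theta_s=\pi/2$ we have
$M^2=m<1$, which gives the existence of $\son$.
\end{proof}

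The next lemma is classical \cite{CF}. We include the short proof, since its inequalities
are used later.

\begin{lemma}\label{back}
Let $\theta_s\in(\theta_M,\pi/2)$. The solution of \eqref{ode} and \eqref{RH0} extends to
an angle $\theta_b\in(0,\theta_s)$ at which $w=0$ and $w'=2U$. The functions $U,T,n$ are
positive on $[\theta_b,\theta_s]$. On $(\theta_b,\theta_s]$ we have $w>0$, $m'>0$, and
$K'<0$. The angle $\theta_b$ is analytic in $\theta_s$ and tends to $0$ as
$\theta_s\to\pi/2$.
\end{lemma}

\begin{proof}
Let $\theta$ decrease from $\theta_s$, as long as $\theta,w,n$ are positive. The equation
for $T$ in \eqref{der} is linear and homogeneous, so $T>0$. Hence $w$, $q$, and $m$
decrease, $U$ increases, and $c$ does not decrease. The solution thus continues until $w$
or $\theta$ vanishes. Moreover,
$(T\sin^2\theta)'=-\frac mn\,T\sin\theta\cos\theta\le0$ and $T\le U\le q(\theta_s)$, so
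\begin{equation}\label{lower}
\sin^2\theta\ge T(\theta_s)\sin^2\theta_s/q(\theta_s).
\end{equation}
Therefore $w$ vanishes first. At that point $S=T=U$, so the zero is simple and depends
analytically on $\theta_s$. For $\theta_s=\pi/2$ the solution is a positive multiple of
$(\cos\theta,\sin\theta)$, for which $w$ has no zero in $(0,\pi/2]$. The last assertion
follows by continuous dependence.
\end{proof}

Since $K'<0$, assumption (A1) holds for $\theta_s\ge\son$, and hence also for $\theta_s$
slightly smaller than $\son$. So mixed-type flows exist at every Mach number.

To linearize the problem, define
\begin{gather*}
\mu=\frac{Uw}{c^2n},\qquad h(\theta)=\int_{\theta_b}^\theta\mu,\qquad t=\tau-h(\theta),\\
p=\e^h\rho\,n\sin\theta,\qquad k=\frac{pK}{n^2},\qquad d=\frac{\e^h\rho}{\sin\theta},\qquad
\kappa=\frac{\cot\theta_s}{n(\theta_s)},\qquad j_0=\sin\theta_s-w(\theta_s).
\end{gather*}
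The functions $p,d$ and the constants $\kappa,j_0$ are positive, and $k$ has the sign of
$1-M^2$.

\begin{lemma}\label{lin}
Let $a=0$. Write the variation of the potential as $\varphi=\e^t\psi(t,\theta,\omega)$,
and let $b$ and $\chi$ be the variations of the cone and of the shock. Then
$\chi=-\e^{-h}\psi/j_0$ at $\theta=\theta_s$, and the linearized problem is
\begin{equation}\label{L0}
\begin{aligned}
L_0\psi:=k(\psi_{tt}+3\psi_t+2\psi)+(p\psi_\theta)_\theta+d\,\psi_{\omega\omega}&=0
&&\text{for }\theta_b<\theta<\theta_s,\\
\psi_\theta&=U(2b+b_t)&&\text{at }\theta=\theta_b,\\
\psi_\theta+\kappa(\psi_t+2\psi)&=0&&\text{at }\theta=\theta_s .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We compute in the variables $(\tau,\theta,\omega)$. The derivative in $\theta$ at fixed
$t$ is then $\mathcal X=\partial_\theta+\mu\partial_\tau$. The variation of the mass flux
is $F=\rho\,(\nabla\varphi-c^{-2}(\mathbf u\cdot\nabla\varphi)\mathbf u)$, with components
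\[
RF_R=\rho\Big(\frac Kn\varphi_\tau+\mu n\mathcal X\varphi\Big),\qquad
RF_\theta=\rho n\mathcal X\varphi,\qquad RF_\omega=\frac{\rho\varphi_\omega}{\sin\theta}.
\]
Consequently,
\begin{align*}
R^2\sin\theta\operatorname{div}F
&=(\partial_\tau+1)(RF_R\sin\theta)+\partial_\theta(RF_\theta\sin\theta)
+\partial_\omega(RF_\omega)\\
&=\e^{-h}\big(k(\varphi_{\tau\tau}+\varphi_\tau)+\mathcal X(p\mathcal X\varphi)
+d\varphi_{\omega\omega}\big)=\e^{t-h}L_0\psi .
\end{align*}
The slip condition is $u_\theta-b_\tau u_R-b_\omega u_\omega/\sin\theta=0$ at
$\theta=\theta_b+b$, where $(u_R,u_\theta,u_\omega)$ are the components of the velocity.
Its variation is $R^{-1}\varphi_\theta-w'b-Ub_\tau=0$. Since $h=\mu=0$ and $w'=2U$ on the
cone, this is the second line of \eqref{L0}.

At the shock, continuity of the potential gives $R^{-1}\varphi+j_0\chi=0$. The normal is
parallel to the jump of the velocity. So the second condition in \eqref{RH} is
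\[
H(\mathbf u):=(\rho\mathbf u-\mathbf e_1)\cdot(\mathbf u-\mathbf e_1)=0 .
\]
For the background flow, $\mathbf u-\mathbf e_1=j_0\mathbf e_\theta$ and
$\rho\mathbf u-\mathbf e_1=(\rho-1)U\mathbf e_R$, with $j_0=(\rho-1)w$. By \eqref{RH0},
\[
\delta H=j_0\rho n(\delta u_\theta+\mu\,\delta u_R)+(\rho-1)U\delta u_R
=j_0\rho n\big(\delta u_\theta+(\mu+\kappa)\delta u_R\big).
\]
By \eqref{ode} we have $\partial_\theta\mathbf u=-S\mathbf e_\theta$. At the shock,
$T=j_0\cot\theta_s$, so $S=j_0\kappa$. The variation of the velocity on the displaced
shock is therefore
$\delta\mathbf u=\nabla\varphi-S\chi\mathbf e_\theta
=\nabla\varphi+\kappa R^{-1}\varphi\,\mathbf e_\theta$.
Hence $\delta H=0$ means $\mathcal X\varphi+\kappa(\varphi_\tau+\varphi)=0$, which is the
third line of \eqref{L0}.
\end{proof}

\section{The Eigenvalue Problem and the Resonant Angles}\label{s3}

The function $\psi=\e^{(\lambda-1)t+\mathrm il\omega}y(\theta)$, with $l\in\mathbb Z$,
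solves \eqref{L0} with $b=0$ if and only if
\begin{equation}\label{eig}
(py')'+\big(\lambda(\lambda+1)k-l^2d\big)y=0,\qquad y'(\theta_b)=0,\qquad
y'(\theta_s)+\kappa(\lambda+1)y(\theta_s)=0 .
\end{equation}
We have to decide when this problem has a nonzero solution with
$\operatorname{Re}\lambda=1$.

\begin{lemma}\label{nonreal}
If $\operatorname{Re}\lambda>-\frac12$ and $\operatorname{Im}\lambda\ne0$, then
\eqref{eig} has only the zero solution.
\end{lemma}

\begin{proof}
Put $E=\int(p|y'|^2+l^2d|y|^2)\ge0$ and $P=\kappa p(\theta_s)|y(\theta_s)|^2\ge0$.
Multiplying the equation by $\bar y$ and integrating, we get
\[
\int_{\theta_b}^{\theta_s}k|y|^2=\frac E{\lambda(\lambda+1)}+\frac P\lambda .
\]
The left side is real. Taking imaginary parts gives
\[
\frac{(2\operatorname{Re}\lambda+1)E}{|\lambda(\lambda+1)|^2}+\frac P{|\lambda|^2}=0 .
\]
Thus $y(\theta_s)=0$. Then $y'(\theta_s)=0$ as well, and $y=0$.
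\end{proof}

For $\lambda=1$ the problem is self-adjoint, with quadratic form
\[
Q_l(y)=\int_{\theta_b}^{\theta_s}\big(py'^2+(l^2d-2k)y^2\big)\dd\theta
+2\kappa p(\theta_s)y(\theta_s)^2\qquad\text{on }H^1(\theta_b,\theta_s).
\]
Since $k/d=K\sin^2\theta/n<1$, this form is positive definite for $|l|\ge2$. For $l=0,1$,
let $y_l$ solve the differential equation in \eqref{eig} with $\lambda=1$,
$y_l(\theta_s)=1$, and $y_l'(\theta_s)=-2\kappa$. Define
\begin{equation}\label{Res}
\Delta_l(\theta_s)=y_l'(\theta_b),\qquad
\Res=\{\theta_s\in(\theta_M,\pi/2):\ \Delta_0\Delta_1=0\}.
\end{equation}
The functions $\Delta_l$ are analytic in $\theta_s$. We have shown:
\begin{equation}\label{nonres}
\text{if }\theta_s\notin\Res,\text{ then \eqref{eig} has only the zero solution for }
\operatorname{Re}\lambda=1,\ l\in\mathbb Z .
\end{equation}

We now prove that $\Res$ contains no angle $\theta_s\le\son$. On $(\theta_b,\theta_s]$,
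set
\[
r=\frac TU\in(0,1),\qquad\eta=\frac{(\gamma+1)mr}n,\qquad\alpha=\frac{Kw^2}{U^2},\qquad
D=m+\alpha=\frac{nw^2}{U^2}>0 .
\]
A dot denotes the derivative with respect to $\log U$, a variable that increases from the
shock to the cone. Thus $D\dot f=-nwf'/U$ for any function $f$. From
\eqref{ode}--\eqref{der} we obtain
\begin{equation}\label{dots}
\begin{aligned}
D(\log w)^{\cdot}&=-(n+r),& D(\log T)^{\cdot}&=(1+n)(1-r),\\
D(\log c^2)^{\cdot}&=(\gamma-1)mr,& D\big(\log(c^2n)\big)^{\cdot}&=\eta+2m .
\end{aligned}
\end{equation}
Since $\eta=(\gamma+1)w^2T/(c^2nU)$ and $\alpha/m=(c^2-q^2)/U^2$, it follows that
\begin{equation}\label{dots2}
(\log\eta)^{\cdot}=-1-\frac{m+\eta+(3+n)r}{m+\alpha},\qquad
\Big(\frac\alpha m\Big)^{\cdot}=\frac{\eta-2\alpha}m,\qquad\dot r\ge-r .
\end{equation}
At the shock, $r=1-1/\rho$, so \eqref{shockineq} gives
\begin{equation}\label{eta0}
\eta(\theta_s)\le2/\rho(\theta_s)<2 .
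\end{equation}

\begin{lemma}\label{inv}
Let $\theta_M<\theta_s\le\son$. Then, on $(\theta_b,\theta_s]$,
\[
\alpha<\frac13\qquad\text{and}\qquad V:=\Big(3+\frac{2r}\eta\Big)\alpha<1+2r .
\]
\end{lemma}

\begin{proof}
Both inequalities hold wherever $K\le0$, and in particular at the shock. As we move
towards the cone, $K$ increases, while $m$ and $\eta$ decrease. By \eqref{dots2}, we have
$\dot\alpha\le\eta-2\alpha$ wherever $\alpha\ge0$.

\smallskip
1. Suppose that $\alpha$ reaches $\frac13$. Consider the interval from the sonic angle
$\theta_*\le\theta_s$, where $\alpha=0$, to the first point where $\alpha=\frac13$. At
that point $\dot\alpha\ge0$, so $\eta\ge\frac23$. Hence $\eta>\alpha\ge0$ on the whole
interval. Since $m<1$, this gives
\[
(\log\eta)^{\cdot}\le-1-\frac{m+\eta}{m+\alpha}\le-1-\frac{1+\eta}{1+\alpha}.
\]
Let $X=U^2/U(\theta_*)^2\ge1$ and $Y=\alpha X\ge0$. Then
\[
\big(\log(\eta(X+Y))\big)^{\cdot}
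\le1-\frac{1+\eta}{1+\alpha}+\frac{\eta-2\alpha}{1+\alpha}
=-\frac\alpha{1+\alpha}\le0 .
\]
So $\eta(X+Y)\le\eta(\theta_*)\le2$ by \eqref{eta0}, and
\[
\frac{\mathrm dY}{\mathrm dX}=\alpha+\frac{\dot\alpha}2\le\frac\eta2\le\frac1{X+Y}.
\]
For $X>1$ we first deduce $Y<X-1$, and then
$\frac{\mathrm d}{\mathrm dX}(Y+Y^2)\le\frac{1+2Y}{X+Y}<1$. Therefore
$X>1+Y+Y^2\ge3Y$. This means $\alpha<\frac13$, a contradiction.

\smallskip
2. We have $V=\big(3m+\frac{2n}{\gamma+1}\big)\frac\alpha m$, and the first factor is an
increasing function of $m$. Hence $\dot V\le(\eta/\alpha-2)V$ wherever $\alpha>0$.
Suppose that there is a first point where $V=1+2r$. There $\alpha>0$, and $3\alpha<1$
forces $\alpha>\eta$. At this point
\[
(1+2r-V)^{\cdot}>-2r+V=1 .
\]
This is impossible at the first zero of a positive function.
\end{proof}

\begin{proposition}\label{pos}
If $\theta_M<\theta_s\le\son$, then $Q_0$ is positive definite.
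\end{proposition}

\begin{proof}
For any $Z\in C^1[\theta_b,\theta_s]$ with $Z(\theta_b)=0$, integration by parts gives
\begin{equation}\label{square}
Q_0(y)=\int p\Big(y'+\frac Zpy\Big)^2+\int\Big(Z'-\frac{Z^2}p-2k\Big)y^2
+(2\kappa p-Z)y^2\big|_{\theta_s}.
\end{equation}
We choose
\[
Z=\frac{pw}n\,v,\qquad v=\frac KU+\sigma,\qquad\sigma=\frac{U\eta}{c^2}.
\]
At the shock, $K\le0$. By \eqref{eta0} and \eqref{RH0},
$wv\le m\eta U/w\le2U/(\rho w)=2\cot\theta_s$ there. So the last term in \eqref{square}
is nonnegative.

The function $pw/n=\e^h\rho w\sin\theta$ has logarithmic derivative $\mu+2U/w$. Hence
\[
Z'-\frac{Z^2}p-2k=\frac p{n^2}\,\mathcal N(v),\qquad
\mathcal N(v):=nwv'+(1+n)Uv-w^2v^2-2K .
\]
Using $n-K=U^2/c^2$ and \eqref{der}, we find
\[
\mathcal N(K/U)=nwK'/U=-\big(\gamma+1-(\gamma-1)K\big)mr .
\]
Put $\gamma_*=\frac{\gamma-1}{\gamma+1}$. Since $(\gamma+1)mr=n\eta$ and $DK=n\alpha$,
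the last expression equals $-U\sigma(D-\gamma_*n\alpha)/m$. Adding the terms that contain
$\sigma$, we get
\[
\frac{\mathcal N(v)}{U\sigma}
=-\frac{D-\gamma_*n\alpha}m-D(\log\sigma)^{\cdot}+1+n-2\alpha-m\eta .
\]
By the definition of $\eta$ and by \eqref{dots}--\eqref{dots2},
\[
\frac{D-\gamma_*n\alpha}m=1+\alpha+\frac{2r\alpha}\eta,\qquad
-D(\log\sigma)^{\cdot}=m+\eta+\big(3+n+(\gamma-1)m\big)r .
\]
Substituting, and using $n\eta=(\gamma+1)mr$ once more, we arrive at
\[
\mathcal N(v)=U\sigma\big(1+(3+n+2\gamma m)r-V\big).
\]
By Lemma \ref{inv}, this is positive on $(\theta_b,\theta_s]$. The assertion follows from
\eqref{square}.
\end{proof}

\begin{proposition}\label{setR}
The critical points of $\theta_b(\cdot)$ are the zeros of $\Delta_0$. There is a smallest
one, $\theta_d$, and $\son<\theta_d$. The set $\Res$ lies in $[\theta_d,\pi/2)$ and has no
accumulation point in this interval. For fixed $\gamma$ and large $M_\infty$, the function
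$\Delta_1$ has a zero in $(\theta_d,\pi/2)$.
\end{proposition}

\begin{proof}
Differentiating the family of self-similar flows with respect to $\theta_s$ gives a
solution of \eqref{L0} that depends only on $\theta$, with $\chi=1$ and
$b=\mathrm d\theta_b/\mathrm d\theta_s$. By Lemma \ref{lin}, this solution is
$\psi=-j_0\e^{h(\theta_s)}y_0$. The condition on the cone gives
\[
2U(\theta_b)\,\frac{\mathrm d\theta_b}{\mathrm d\theta_s}=-j_0\e^{h(\theta_s)}\Delta_0 ,
\]
which proves the first assertion.

Let $\Lambda_l=\min\{Q_l(y):\|y\|_{L^2}=1\}$. These numbers are continuous in $\theta_s$,
and $\Lambda_0<\Lambda_1$. If $\Lambda_l=0$, then $\Delta_l=0$. If $\Lambda_l>0$, then
$y_l>0$ on $[\theta_b,\theta_s]$. Indeed, if $y_l$ had a zero, cutting it off to the left
of that zero would give a nonzero function on which $Q_l$ vanishes. In this case the
identity $Q_l(y_l)=-p(\theta_b)y_l(\theta_b)\Delta_l$ shows that $\Delta_l<0$.

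By Proposition \ref{pos}, $\theta_b(\cdot)$ therefore has positive derivative on
$(\theta_M,\son]$. It is positive and tends to $0$ at $\pi/2$, so it has a smallest
critical point $\theta_d>\son$. By continuity, $\Lambda_0>0$ on $(\theta_M,\theta_d)$,
and hence $\Lambda_1>0$ on $(\theta_M,\theta_d]$. Thus $\Res\subset[\theta_d,\pi/2)$. The
analytic function $\Delta_0\Delta_1$ is not identically zero, so its zeros are isolated.

For the last assertion, it is enough to find an angle with $\Lambda_1<0$. At the shock,
$U/w=\rho\cot\theta_s$. For $M_\infty>\sqrt2$ we can therefore choose
$\theta_s\in(\pi/4,\pi/2)$ so that $U=w$ there. Let $M_\infty\to\infty$. By \eqref{rho},
$\rho(\theta_s)\to\infty$, and so $\theta_s\to\pi/2$. By \eqref{shockineq},
$M^2\le M(\theta_s)^2=2m(\theta_s)\to0$. Hence $n$, $K$, $\e^h$, and
$\rho/\rho(\theta_s)$ tend to $1$ uniformly, and $\kappa\to0$. The angle $\theta_b$ stays
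away from $0$ by \eqref{lower}. It stays away from $\pi/2$ because
$w'\le(1+1/n)\sqrt2\,w(\theta_s)$. Testing with $y=\sin\theta$, we obtain
\[
\frac{Q_1(\sin\theta)}{\rho(\theta_s)}
=\int_{\theta_b}^{\pi/2}(3\cos^2\theta-1)\sin\theta\dd\theta+o(1)
=-\sin^2\theta_b\cos\theta_b+o(1).
\]
This is negative for large $M_\infty$.
\end{proof}

\section{Energy Estimates across the Sonic Cone}\label{s4}

In this section and the next, (A1) holds and $\theta_s\notin\Res$. We write $z$ for the
angular variable in the fixed domain
\[
\D=\{(t,z,\omega)\in\R\times(\theta_b,\theta_s)\times\T\},\qquad
\partial\D=\Sigma=\Sigma_b\cup\Sigma_s ,
\]
and $\nabla\psi=(\psi_t,\psi_z,\psi_\omega)$. Functions are real-valued, and
$\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\D)$. The norms of $H^j(\D)$ and
$H^j(\Sigma)$ are denoted by $\|\cdot\|_j$ and $|\cdot|_j$. We put
\[
\tn\psi_j=\|\psi\|_j+|\psi|_{j-1}+|\nabla\psi|_{j-1}.
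\]
The boundary operator is $B\psi=\psi_z$ on $\Sigma_b$ and
$B\psi=\psi_z+\kappa(\psi_t+2\psi)$ on $\Sigma_s$.

Let $P_J$ be the orthogonal projection onto the frequencies $|\xi|\le J$, $|l|\le J$ in
$(t,\omega)$, and let $P_\infty$ be the identity. It commutes with $L_0$ and $B$.

\begin{lemma}\label{band}
For $J<\infty$, the map $(L_0,B)$ is an isomorphism from $P_JH^2(\D)$ onto
$P_JL^2(\D)\times P_JL^2(\Sigma)$.
\end{lemma}

\begin{proof}
The Fourier transform in $(t,\omega)$ leads to the inhomogeneous version of \eqref{eig}
with $\lambda=1+\mathrm i\xi$. Since $p>0$, this is a regular two-point boundary value
problem. It is uniquely solvable by \eqref{nonres}. Its solution operator is continuous in
$\xi$, and hence is uniformly bounded for $|\xi|,|l|\le J$.
\end{proof}

Let $A(t,z,\omega)$ be a real symmetric $3\times3$ matrix with $A_{zz}=0$, and set
\[
L^J\psi=L_0\psi+P_J(A:\nabla^2\psi),\qquad L=L^\infty .
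\]

\begin{proposition}\label{energy}
There are positive constants $\delta_1,J_0,C$ such that, if
$\|A\|_{W^{1,\infty}}\le\delta_1$ and $J_0\le J\le\infty$, then
\begin{equation}\label{E1}
\tn\psi_1\le C\big(\|L^J\psi\|_0+|B\psi|_0\big)\qquad\text{for all }\psi\in P_JH^2(\D).
\end{equation}
\end{proposition}

\begin{proof}
The identities below are obtained for smooth functions with compact support in $t$, and
extend to $H^2(\D)$ by density. We write $c_0$ for positive constants, and put
\[
\mathcal E=\|\psi_z\|_0^2+\|\psi_\omega\|_0^2+\int_{\Sigma_s}\psi_t^2,\qquad
\mathcal O=\|\psi\|_0^2+|B\psi|_0\tn\psi_1 .
\]
Note that $|B\psi|_0^2\le C\mathcal O$. The trace inequality in $z$ and the definition of
$B$ give
\begin{equation}\label{trace}
|\psi|_0^2+|\psi_z|_0^2\le C(\mathcal E+\mathcal O).
\end{equation}

\smallskip
1. \emph{Dissipation at the shock.} The product $k(\psi_{tt}+3\psi_t)(\psi_t+3\psi)$ is a
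$t$-derivative. Therefore
\begin{align*}
-\langle L_0\psi,\psi_t+3\psi\rangle
&=3\int_\D\big(p\psi_z^2+d\psi_\omega^2-2k\psi^2\big)
+\int_{\Sigma_s}\kappa p\,(\psi_t^2+6\psi^2)\\
&\quad+\Big(\int_{\Sigma_b}-\int_{\Sigma_s}\Big)p\,(\psi_t+3\psi)B\psi .
\end{align*}
No term $k\psi_t^2$ appears, and so
\begin{equation}\label{m1}
-\langle L_0\psi,\psi_t+3\psi\rangle\ge c_0\mathcal E-C\mathcal O .
\end{equation}

\smallskip
2. \emph{The remaining derivatives.} By (A1) and Lemma \ref{back}, $k(\theta_b)>0$, and
$k$ has at most one zero in $(\theta_b,\theta_s]$, at which $k'<0$. Choose a smooth
function $\beta(z)$ with $\beta(\theta_b)=1$ and $\beta(\theta_s)=-1$ that is negative at
this zero. Then $(k\beta)'>0$ where $k=0$. So we can fix $C_1>0$ such that
\begin{equation}\label{C1}
\tfrac12(k\beta)'+C_1k^2>0\qquad\text{on }[\theta_b,\theta_s].
\end{equation}
Integration by parts yields
\begin{align*}
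\langle L_0\psi,\beta\psi_z\rangle
&=\frac12\int_\D\big((k\beta)'\psi_t^2+(d\beta)'\psi_\omega^2+(p'\beta-p\beta')\psi_z^2\big)
+\int_\D k\beta(3\psi_t+2\psi)\psi_z\\
&\quad+\frac12\int_\Sigma\big(k\psi_t^2+d\psi_\omega^2-p\psi_z^2\big),\\
-\langle L_0\psi,k\psi\rangle
&=\int_\D\big(k^2\psi_t^2-2k^2\psi^2+p\psi_z(k\psi)_z+kd\psi_\omega^2\big)
+\Big(\int_{\Sigma_b}-\int_{\Sigma_s}\Big)pk\psi\psi_z .
\end{align*}
We use \eqref{C1}, \eqref{trace}, $k(\theta_b)>0$, and Young's inequality for the term
with $\psi_t\psi_z$. This gives
\begin{equation}\label{m2}
\langle L_0\psi,\beta\psi_z-C_1k\psi\rangle
\ge c_0\Big(\|\psi_t\|_0^2+\int_{\Sigma_b}\psi_t^2+|\psi_\omega|_0^2\Big)
-C(\mathcal E+\mathcal O).
\end{equation}
Set $\mathcal M\psi=\beta\psi_z-C_1k\psi-C_2(\psi_t+3\psi)$, with $C_2$ large. By
\eqref{trace}, \eqref{m1}, and \eqref{m2},
\begin{equation}\label{m3}
\langle L_0\psi,\mathcal M\psi\rangle\ge c_0\tn\psi_1^2-C\mathcal O .
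\end{equation}

\smallskip
3. \emph{The perturbation.} Since $P_J\mathcal M\psi=\mathcal M\psi$, we have
$\langle P_J(A:\nabla^2\psi),\mathcal M\psi\rangle
=\langle A:\nabla^2\psi,\mathcal M\psi\rangle$. With subscripts denoting derivatives,
\[
2\psi_{ij}\psi_{i'}=(\psi_i\psi_{i'})_j+(\psi_j\psi_{i'})_i-(\psi_i\psi_j)_{i'},\qquad
\psi_{ij}\psi=(\psi_i\psi)_j-\psi_i\psi_j .
\]
One integration by parts therefore gives
$|\langle A:\nabla^2\psi,\mathcal M\psi\rangle|\le C\delta_1\tn\psi_1^2$. For small
$\delta_1$, it follows from \eqref{m3} that
\begin{equation}\label{garding}
\tn\psi_1\le C_3\big(\|L^J\psi\|_0+|B\psi|_0+\|\psi\|_0\big),
\end{equation}
where $C_3$ is independent of $A$ and $J$.

\smallskip
4. \emph{Low frequencies.} We have $\|(1-P_{J_0})\psi\|_0\le J_0^{-1}\|\psi\|_1$. Fix
$J_0\ge4C_3$. Since $A_{zz}=0$, each term of $A:\nabla^2\psi$ can be written as
$\partial_i(A_{ij}\psi_j)-(\partial_iA_{ij})\psi_j$ with $i\in\{t,\omega\}$. Hence
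$\|P_{J_0}(A:\nabla^2\psi)\|_0\le C(1+J_0)\delta_1\|\psi\|_1$. For $J\ge J_0$, Lemma
\ref{band} now gives
\[
\|P_{J_0}\psi\|_0\le C(J_0)\big(\|L^J\psi\|_0+|B\psi|_0+\delta_1\|\psi\|_1\big).
\]
Insert these bounds into \eqref{garding} and decrease $\delta_1$. This proves \eqref{E1}.
\end{proof}

\section{Approximate Solutions and Solvability of the Linear Problem}\label{s5}

A subscript $\mathrm u$ marks a uniformly local norm, that is, the supremum over $t_0$ of
the corresponding norm on $\{|t-t_0|<1\}$. We use the weights
\[
W(t)=\operatorname{sech}\big(\nu(t-t_0)\big),\qquad0<\nu\le1,\quad t_0\in\R .
\]
They satisfy $|W^{(i)}|\le C_i\nu W$ for $i\ge1$. For fixed $\nu$, the norm
$\|f\|_{j,\mathrm u}$ is equivalent to $\sup_{t_0}\|Wf\|_j$, and likewise on $\Sigma$.

\begin{lemma}\label{weight}
Let $\|A\|_{W^{1,\infty}}\le\delta_1$, and let $\nu$ be small. If
$\|\psi\|_{2,\mathrm u}<\infty$, then, uniformly in $t_0$,
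\[
\tn{W\psi}_1\le C\big(\|WL\psi\|_0+|WB\psi|_0\big).
\]
\end{lemma}

\begin{proof}
Apply \eqref{E1} to $W\psi\in H^2(\D)$. The commutators satisfy
$\|[L,W]\psi\|_0+|[B,W]\psi|_0\le C\nu\tn{W\psi}_1$ and can be absorbed.
\end{proof}

Since $N-1>\frac52$, the Sobolev inequalities on unit cylinders give
$\|A\|_{W^{1,\infty}}\le C\|A\|_{N-1,\mathrm u}$, as well as the usual product and
commutator estimates
\begin{equation}\label{moser}
\|Af\|_i\le C\|A\|_{N-1,\mathrm u}\|f\|_i,\qquad
\|[\partial^i,A]f\|_0\le C\|A\|_{N-1,\mathrm u}\|f\|_{N-2}.
\end{equation}
Here $0\le i\le N-1$, and $\partial^i$ is any derivative of order $i$.

\begin{proposition}\label{solve}
There are $\delta_2,C>0$ with the following property. Let
$\|A\|_{N-1,\mathrm u}\le\delta_2$, and let $f$ and $g$ have finite norms in \eqref{EN}.
Then the problem $L\psi=f$, $B\psi=g$ has a unique solution with
$\|\psi\|_{2,\mathrm u}<\infty$, and
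\begin{equation}\label{EN}
\tn\psi_{N,\mathrm u}\le C\big(\|f\|_{N-1,\mathrm u}+|g|_{N-1,\mathrm u}\big).
\end{equation}
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma \ref{weight}. For existence, we first assume that
$f\in H^{N-1}(\D)$ and $g\in H^{N-1}(\Sigma)$.

\smallskip
1. \emph{Approximate solutions.} Let $J_0\le J<\infty$. On the range of $P_J$, the
derivatives in $t$ and $\omega$ are bounded operators. The only term of $L^J\psi$ with two
$z$-derivatives is $p\psi_{zz}$. So \eqref{E1} implies
$\|\psi\|_2\le C(J)(\|L^J\psi\|_0+|B\psi|_0)$ on $P_JH^2(\D)$. The same bound holds with
$sA$ in place of $A$, for $0\le s\le1$. By Lemma \ref{band} and the method of continuity,
there is $\psi^J\in P_JH^2(\D)$ with
\[
L^J\psi^J=P_Jf,\qquad B\psi^J=P_Jg .
\]
If $\psi^J\in H^i$ with $2\le i\le N$, then its derivatives in $(t,\omega)$ also lie in
$H^i$. The equation and \eqref{moser} then give $\psi^J_{zz}\in H^{i-1}$, so
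$\psi^J\in H^{i+1}$. Thus $\psi^J\in H^{N+1}(\D)$.

\smallskip
2. \emph{Uniform bounds and convergence.} Let $\mathcal T$ be the sum of
$\tn{\partial^i\psi^J}_1$ over all derivatives in $(t,\omega)$ of order $i\le N-1$. These
derivatives commute with $L_0$, $B$, and $P_J$. By \eqref{E1} and \eqref{moser},
\[
\mathcal T\le C\big(\|f\|_{N-1}+|g|_{N-1}+\delta_2\|\psi^J\|_N\big).
\]
The quantity $\mathcal T$ controls the boundary part of $\tn{\psi^J}_N$. It also controls
all interior derivatives of order at most $N$ that contain at most one $z$-derivative.
Solve the equation for $\psi^J_{zz}$ and argue by induction on the number of
$z$-derivatives. This gives
\[
\|\psi^J\|_N\le C\big(\mathcal T+\|f\|_{N-2}+\delta_2\|\psi^J\|_N\big).
\]
For small $\delta_2$ we conclude that $\psi=\psi^J$ satisfies
\begin{equation}\label{glob}
\tn\psi_N\le C\big(\|f\|_{N-1}+|g|_{N-1}\big),
\end{equation}
with $C$ independent of $J$. A subsequence converges weakly in $H^N(\D)$ as $J\to\infty$.
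The limit $\psi$ solves $L\psi=f$, $B\psi=g$, and satisfies \eqref{glob} by lower
semicontinuity. By \eqref{E1}, it is the only solution in $H^2(\D)$.

\smallskip
3. \emph{Localization.} The function $W\psi$ is the $H^2$ solution with data
$Wf+[L,W]\psi$ and $Wg+[B,W]\psi$. Moreover,
\[
\|[L,W]\psi\|_{N-1}+|[B,W]\psi|_{N-1}\le C\nu\tn{W\psi}_N<\infty .
\]
We apply \eqref{glob} to $W\psi$, fix $\nu$ small, and take the supremum over $t_0$. This
proves \eqref{EN} for the data considered so far.

For general data, multiply $(f,g)$ by cut-off functions of $t$ that have uniformly bounded
derivatives and equal $1$ on intervals exhausting $\R$. The corresponding solutions satisfy
\eqref{EN} uniformly. A subsequence converges weakly on bounded sets to the required
solution.
\end{proof}

\section{Existence and Uniqueness of Global Shock Solutions}\label{s6}

We first transform the free boundary problem into a scalar problem in $\D$. Let
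$G(\theta)=\cos\theta-U(\theta)$, so that $G(\theta_s)=0$ and $G'(\theta_s)=-j_0<0$. Choose
a smooth function $\zeta(z)$ that equals $1$ near $\theta_s$ and $0$ near $\theta_b$, and
such that $G'\ne0$ on its support. Given $\psi(t,z,\omega)$, put
$\hat z=z+(1-\zeta(z))b(t,\omega)$ and
\begin{equation}\label{hodo}
\begin{gathered}
\tau=t+h(z),\qquad\theta=\hat z+\frac{\zeta(z)\e^{-h(z)}}{G'(z)}\,\psi,\\
R^{-1}\Phi=\cos\theta+\zeta(z)\,a(\tau,\theta,\omega)-G(\hat z)
+(1-\zeta(z))\e^{-h(z)}\psi .
\end{gathered}
\end{equation}
The next lemma does not use the assumption $\theta_s\notin\Res$.

\begin{lemma}\label{reduce}
For small $\varepsilon$, formulas \eqref{hodo} give a one-to-one correspondence between the
shock solutions with small $\operatorname{dist}_2$ and the solutions, small in
$C^2(\overline\D)$, of a problem
\begin{equation}\label{NL}
L_0\psi+\mathcal A[\psi]:\nabla^2\psi=\mathcal F[\psi]\ \text{ in }\D,\qquad
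B\psi=\mathcal G[\psi]\ \text{ on }\Sigma .
\end{equation}
The following properties hold.
\begin{enumerate}
\item[(a)] Let $2\le j\le N-2$. If one of $\|\psi\|_{C^j}+\varepsilon$ and
$\operatorname{dist}_j(\Phi,\chi)+\varepsilon$ is small, then the two are comparable.
\item[(b)] The matrix $\mathcal A$ is symmetric, and $\mathcal A_{zz}=0$. Each of
$\mathcal A,\mathcal F,\mathcal G$ is a fixed smooth function of $z$, of
$\mathbf y=(\psi,\nabla\psi)$, and of the derivatives of order at most two of $b$ at
$(t,\omega)$ and of $a$ at $(\tau,\theta,\omega)$.
\item[(c)] For $a=0$, the linearization of \eqref{NL} with respect to $(\psi,b)$ at $(0,0)$
is \eqref{L0}. In particular, for $a=b=0$ we have $\mathcal A=O(|\mathbf y|)$ and
$\mathcal F,\mathcal G=O(|\mathbf y|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a=0$, formulas \eqref{hodo} give
\begin{equation}\label{good}
R^{-1}\Phi-U(\theta)=G(\theta)-G(\hat z)+(1-\zeta)\e^{-h}\psi
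=\e^{-h}\psi+O(\psi^2+|b\psi|).
\end{equation}
Regard \eqref{hodo} as a map $(t,z,\omega,\psi)\mapsto(\tau,\theta,\omega,R^{-1}\Phi-U)$.
For $a=b=0$ it sends $(t,z,\omega,0)$ to $(t+h(z),z,\omega,0)$. By \eqref{good}, it is a
diffeomorphism on a neighborhood of $\overline\D\times\{0\}$ whose size is independent of
$t$. The data change the map by $O(\varepsilon)$ in $C^{N+2}$. Hence the map and its inverse
take graphs of small functions to graphs of small functions, with the bounds in (a).

Near $z=\theta_b$ we have $\theta=z+b$, and $\tau=t$ at $z=\theta_b$. So $\Sigma_b$
corresponds to $\Gamma$. Near $z=\theta_s$ we have $\Phi^--\Phi=R\,G(z)$. So $\Sigma_s$
corresponds exactly to the surface on which $\Phi=\Phi^-$. The inequality $\rho>\rho^-$
holds by closeness to the background flow. What is left is equation \eqref{eq}, the slip
condition, and the condition
\[
(\rho\nabla\Phi-\rho^-\nabla\Phi^-)\cdot(\nabla\Phi-\nabla\Phi^-)=0\qquad\text{on the shock.}
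\]

Under a point transformation, the first derivatives of the new unknown are functions of
the old derivatives of order at most one. The new second derivatives are affine in the old
second derivatives. Thus $\e^{h-t}R^2\sin\theta\operatorname{div}(\rho\nabla\Phi)=0$ is a
quasilinear equation for $\psi$, and the two boundary conditions are of first order. By
invariance under dilations and rotations about the axis, $t$ and $\omega$ enter only through
the data.

For $a=0$, the first variation of $\Phi$ at a fixed point of space is
$R\e^{-h}\psi=\e^t\psi$, by \eqref{good}. After the shock condition is multiplied by a
nonzero constant, Lemma \ref{lin} shows that the linearized problem is \eqref{L0}. Finally,
we multiply the equation by the factor, close to $1$, that makes the coefficient of
$\psi_{zz}$ equal to $p$. This does not change the linearization, and we obtain (b) and (c).
\end{proof}

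Regard $\mathcal A,\mathcal F,\mathcal G$ as functions of $(t,z,\omega,\mathbf y)$. By (A2),
they differ by $O(\varepsilon)$ in $C^N$ from the functions obtained for $a=b=0$. The
composition estimates in $H^{N-1}$, on unit cylinders and on their boundaries, therefore
give
\begin{equation}\label{nonl}
\begin{gathered}
\|\mathcal A[\psi]\|_{N-1,\mathrm u}\le C\big(\varepsilon+\tn\psi_{N,\mathrm u}\big),\\
\|\mathcal F[\psi]\|_{N-1,\mathrm u}+|\mathcal G[\psi]|_{N-1,\mathrm u}
\le C\big(\varepsilon+\tn\psi_{N,\mathrm u}^2\big),
\end{gathered}
\end{equation}
whenever $\tn\psi_{N,\mathrm u}$ is small. The bound for $\mathcal G$ uses the fact that
$\tn\psi_N$ controls the trace of $\nabla\psi$ in $H^{N-1}(\Sigma)$. We also recall that
$\|\psi\|_{C^{N-2}}\le C\|\psi\|_{N,\mathrm u}$.

\begin{proposition}\label{exist}
Let {\rm(A1)} hold, let $\theta_s\notin\Res$, and let $\varepsilon$ be small. Then
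\eqref{NL} has a solution with $\tn\psi_{N,\mathrm u}\le C\varepsilon$.
\end{proposition}

\begin{proof}
Set $\psi^0=0$, and define $\psi^{i+1}$ by
\[
L_0\psi^{i+1}+\mathcal A[\psi^i]:\nabla^2\psi^{i+1}=\mathcal F[\psi^i],\qquad
B\psi^{i+1}=\mathcal G[\psi^i].
\]
As long as $\tn{\psi^i}_{N,\mathrm u}$ is small, Proposition \ref{solve} and \eqref{nonl}
give $\tn{\psi^{i+1}}_{N,\mathrm u}\le C_4(\varepsilon+\tn{\psi^i}_{N,\mathrm u}^2)$. So,
for small $\varepsilon$, the sequence is well defined and
$\tn{\psi^i}_{N,\mathrm u}\le2C_4\varepsilon$. The difference $\phi^i=\psi^{i+1}-\psi^i$
satisfies
\begin{align*}
L_0\phi^i+\mathcal A[\psi^i]:\nabla^2\phi^i
&=\mathcal F[\psi^i]-\mathcal F[\psi^{i-1}]
-\big(\mathcal A[\psi^i]-\mathcal A[\psi^{i-1}]\big):\nabla^2\psi^i,\\
B\phi^i&=\mathcal G[\psi^i]-\mathcal G[\psi^{i-1}].
\end{align*}
The right sides are bounded pointwise by $C\varepsilon(|\phi^{i-1}|+|\nabla\phi^{i-1}|)$.
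Lemma \ref{weight} gives
$\tn{\phi^i}_{1,\mathrm u}\le C\varepsilon\tn{\phi^{i-1}}_{1,\mathrm u}$. Thus $\psi^i$
converges in $\|\cdot\|_{1,\mathrm u}$, and by interpolation in $\|\cdot\|_{N-1,\mathrm u}$.
The limit solves \eqref{NL} and inherits the bound by weak compactness.
\end{proof}

\begin{proposition}\label{compare}
Let {\rm(A1)} hold and $\theta_s\notin\Res$. There is $\delta_3>0$ with the following
property. Let $\psi,\tilde\psi$ solve \eqref{NL} with data $(a,b)$, $(\tilde a,\tilde b)$
of size at most $\delta_3$, and let $\|\psi\|_{C^2},\|\tilde\psi\|_{C^2}\le\delta_3$. Let
$\Theta(t)$ be the supremum, over $|\tau-t|\le h(\theta_s)$, of the absolute values of the
derivatives of order at most two of $a-\tilde a$ and $b-\tilde b$. Then, uniformly in $t_0$,
\begin{equation}\label{comp}
\tn{W(\psi-\tilde\psi)}_1\le C\|W\Theta\|_{L^2(\R)} .
\end{equation}
\end{proposition}

\begin{proof}
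Let $\phi=\psi-\tilde\psi$ and $A=\mathcal A[\psi]$, so that
$\|A\|_{W^{1,\infty}}\le C\delta_3$. Subtract the two problems as in the previous proof.
Then $L\phi$ and $B\phi$ are bounded pointwise by
$C\delta_3(|\phi|+|\nabla\phi|)+C\Theta$. Apply Lemma \ref{weight} and absorb the first
term.
\end{proof}

\begin{proof}[Proof of the Main Theorem, parts {\rm(i)} and {\rm(ii)}]
Define $\Res$ by \eqref{Res}. The inequality $\son<\theta_d$ and the stated properties of
$\Res$ are contained in Proposition \ref{setR}. Existence and \eqref{stab} follow from
Proposition \ref{exist} and Lemma \ref{reduce}. Uniqueness follows from Lemma \ref{reduce}
and from \eqref{comp} with $\Theta=0$.

By \eqref{stab}, the function $1-M^2$ of the perturbed flow differs from $K(\theta)$ by
$O(\varepsilon)$ in $C^{N-3}$, and $N-3\ge1$. In the mixed case, $K$ has a single zero
$\theta_*$, which lies in $(\theta_b,\theta_s)$, and $K'(\theta_*)<0$. The implicit function
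theorem gives $\chi_*$ and its bound. The flow is supersonic for $\theta>\theta_*+\chi_*$ and
subsonic for $\theta<\theta_*+\chi_*$. On the sonic surface,
\[
R\,\nabla\Phi\cdot\nabla(\theta-\chi_*)=-w(\theta_*)+O(\varepsilon)<0 .
\]
This proves (ii).
\end{proof}

\section{Asymptotic Behavior and Loss of Stability at Resonant Angles}\label{s7}

\begin{proof}[Proof of the Main Theorem, part {\rm(iii)}]
If the data do not depend on $\tau$, then \eqref{NL} is invariant under translations in $t$.
By uniqueness, $\psi$ does not depend on $t$. Then \eqref{hodo} shows that $R^{-1}\Phi$ and
$\chi$ do not depend on $\tau$.

Let $\psi_\pm$ be the solution for $(a_\pm,b_\pm)$, and apply \eqref{comp} with
$\tilde\psi=\psi_\pm$. The function $\Theta$ is bounded and tends to zero as
$t\to\pm\infty$. Hence $\|W\Theta\|_{L^2}\to0$ as $t_0\to\pm\infty$. So $\psi-\psi_\pm$ tends
to zero in $H^1(\{|t-t_0|<1\})$. It is bounded in $H^N$ on these cylinders, and $H^N$ embeds
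compactly in $C^2$. The convergence therefore holds in $C^2$.

By \eqref{hodo}, the difference of the two angles $\theta$ at a point $(t,z,\omega)$ tends
to zero uniformly, together with its first derivatives. The same is true of the difference
of the two values of $R^{-1}\Phi$, and so the difference of the velocities tends to zero as
well. Taking $z=\theta_s$ gives the assertion on $\chi$. The assertion on the velocity at a
common point of $\Omega\cap\Omega_\pm$ follows, because $\nabla\Phi_\pm$ is a Lipschitz
function of the angles.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part {\rm(iv)}]
Let $\Delta_l(\theta_s)=0$ with $l\in\{0,1\}$. Then $y_l$ solves \eqref{eig} with
$\lambda=1$, and $y_l(\theta_b)\ne0$ because $y_l'(\theta_b)=0$. Take $a=0$ and
$b=\epsilon\cos l\omega$. Suppose that shock solutions with
$\operatorname{dist}_2=O(\epsilon)$ exist along a sequence $\epsilon\to0+$. By Lemma
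\ref{reduce}, they correspond to functions $\psi$ with $\|\psi\|_{C^2}=O(\epsilon)$ that
satisfy, uniformly,
\[
L_0\psi=O(\epsilon^2),\qquad
B\psi|_{\Sigma_b}=2U(\theta_b)\,\epsilon\cos l\omega+O(\epsilon^2),\qquad
B\psi|_{\Sigma_s}=O(\epsilon^2).
\]
Multiply the equation by $y_l(z)\cos l\omega$ and integrate by parts in $(z,\omega)$. We
obtain
\begin{multline*}
\frac{\mathrm d}{\mathrm dt}\int_\T\Big(\int_{\theta_b}^{\theta_s}k(\psi_t+3\psi)y_l\dd z
-\kappa\,(p\psi y_l)\big|_{z=\theta_s}\Big)\cos l\omega\dd\omega\\
=2\epsilon\,(pUy_l)(\theta_b)\int_\T\cos^2l\omega\dd\omega+O(\epsilon^2).
\end{multline*}
For small $\epsilon$, the right side has a fixed sign and is bounded away from zero,
uniformly in $t\in\R$. But the function differentiated on the left is bounded. This is a
contradiction. The last two assertions of (iv) now follow from Proposition \ref{setR}.
\end{proof}

\end{document}
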